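\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stable embedded hypersurfaces in every dimension]{Stable embedded free boundary minimal hypersurfaces in $\mathbb B^{n+1}$ for every $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\ge2$ the closed unit ball $\mathbb B^{n+1}$ contains no complete two-sided stable embedded free boundary minimal hypersurface, and that those of finite index are compact. The same holds in all compact manifolds with positive Ricci curvature and convex or empty boundary, and in those with nonnegative Ricci curvature and strictly convex boundary. No properness, curvature bound or area bound is assumed.
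\end{abstract}

\maketitle

\section{Introduction}

Let $F:M^n\to(X^{n+1},g)$ be a two-sided minimal immersion which maps $\p M$ into $\p X$ and is orthogonal to $\p X$ there. Either boundary may be empty. The second variation of area is
\[
Q(f)=\int_M|\nabla f|^2-\int_M\bigl(|A|^2+\Ric_X(\nu,\nu)\bigr)f^2-\int_{\p M}h_{\p X}(\nu,\nu)f^2 ,
\]
and $M$ is stable if $Q\ge0$ on compactly supported functions. When $M$ is compact, the function $f=1$ shows that positive Ricci curvature and a convex boundary force instability. When $M$ is only complete, this function is not admissible, and the corresponding statements have been proved in low dimensions.

For closed $X$, the case $n=2$ follows from the radius estimate of Schoen and Yau \cite{SY83}. Shen and Ye \cite{ShY} extended that estimate using bi-Ricci curvature, and Chodosh, Li and Stryker \cite{CLS} treated $4$-manifolds of positive sectional curvature. Complete two-sided stable hypersurfaces of $\mathbb S^{n+1}$ are excluded for $n\le5$ by Catino, Mastrolia and Roncoroni \cite{CMR} and for $n=6$ by Wang \cite{Wang}. For immersions, positive Ricci curvature alone is not enough: Maximo, Reiser and Semola \cite[Theorem D]{MRS} found a counterexample with $n=3$.

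In the unit ball, nonexistence is due to Carlotto and Franz \cite{CF} for $n=2$, to Wu \cite{Wu} for $n=3$, and to Hong and Wu \cite{HW} for $n=4,5$. Li and Ruan then added $n=6$ and weakened stability to finite index.

\begin{theorem}[\cite{Wu,HW,LR}]\label{known}
For $3\le n\le6$, a complete two-sided immersed free boundary minimal hypersurface of finite index in $\mathbb B^{n+1}$ is compact. In particular, none is stable.
\end{theorem}

Two difficulties appear in higher dimensions. The $\mu$-bubble inequalities of \cite{HW} and the potential-theoretic inequalities of \cite{LR} close only for small $n$. Both proofs also use curvature estimates coming from the stable Bernstein theorem, which holds for $n\le6$ (see \cite{HLW}) and fails for $n\ge7$. The usual substitute is the regularity theory of Schoen and Simon \cite{SS}; see also \cite{Bel,BLPS}. It is designed for hypersurfaces with area bounds, whereas a complete noncompact minimal hypersurface of a compact manifold has infinite area.

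We remove the restriction on the dimension for embedded hypersurfaces. Here \emph{embedded} means that $F$ is a homeomorphism onto its image, which need not be closed. \emph{Complete} means complete as a metric space, boundary included. All manifolds are connected.

\begin{theorem}\label{main}
Let $n\ge2$, and let $(X^{n+1},g)$ be a compact Riemannian manifold such that either
\begin{enumerate}
\item[(i)] $\Ric_X>0$ and $\p X$ is empty or convex, or
\item[(ii)] $\Ric_X\ge0$ and $\p X$ is nonempty and strictly convex.
\end{enumerate}
Then every complete two-sided embedded free boundary minimal hypersurface of finite index in $X$ is compact, and none is stable.
\end{theorem}

The theorem applies in every dimension to the unit ball, to every bounded Euclidean domain with positive principal curvatures, and to the round sphere. By the example in \cite{MRS}, it is false for immersions. Taking $\p M=\emptyset$, it also shows that complete two-sided embedded minimal hypersurfaces of finite index in $\R^{n+1}$ are unbounded, a statement in the direction of the Calabi--Yau theorem of Colding and Minicozzi \cite{CM}. We do not settle the problem for general immersions in the ball or the sphere, and our proof does not cover injective immersions that accumulate on themselves.

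The missing curvature estimate is replaced by the following theorem, which does hold for all immersions.

\begin{theorem}\label{flat}
Given $n\ge2$, $R>1$ and $\delta>0$, there is $\eps>0$ with the following property. If $M^n\to\R^{n+1}$ is a complete two-sided stable minimal immersion and $|A|\le\eps$ on an intrinsic ball $B_1(x)$, then $|A|\le\delta$ on $B_R(x)$.
\end{theorem}

Let us outline the argument. The starting point is a local form of the one-end theorem of Cao, Shen and Zhu \cite{CSZ}: on a stable hypersurface, a function which is almost the indicator of a union of components is close to such an indicator. We prove this by a De Giorgi iteration. Applied to level sets of a resolvent, it separates a flat sheet from the rest of $M$, however large the area of the rest may be. This gives Theorem \ref{flat} and its Riemannian version.

It follows that $1+|A|$ is comparable to $1/r$ somewhere in every ball of radius comparable to the curvature scale $r$. We deduce Hardy and Rellich inequalities with the weights $r^{-2}$ and $r^{-4}$. Together with completeness, they produce compactly supported functions $\psi\le r$ which are almost subharmonic and have $\int r\psi$ as large as we like.

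Embeddedness enters last. Let $\tau$ be the distance from a point of $M$ to the other sheets of comparable curvature scale. Since $X$ has finite volume, $\int r\tau<\infty$, so $\psi/\tau$ must be very large somewhere. Near its maximum, $\tau$ is bounded above by a positive Jacobi field that touches $\psi$, and the curvature assumptions give a contradiction. The use of the gap between sheets as a Jacobi field, and of one-sided curvature estimates, follows the theory of embedded surfaces in \cite{CM,MR}. Embeddedness has also been used to remove a dimension restriction by Niu \cite{Niu}, for properly embedded hypersurfaces of constant mean curvature.

Section 2 collects integral inequalities. Section 3 proves the propagation of flatness. Section 4 constructs the subsolutions, and Section 5 studies the gap function and proves Theorem \ref{main}. A boundary computation is left to the appendix.

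\section{Integral Inequalities}

Let $(X,g)$ be compact with convex or empty boundary, and put $X_\sigma=(X,\sigma^{-2}g)$ for $0<\sigma\le1$. In Sections 2--4, $F:M\to X_\sigma$ is a complete two-sided free boundary minimal immersion such that
\begin{equation}\label{stab}
\int|A|^2f^2\le\int|\nabla f|^2+L\sigma^2\int f^2
\end{equation}
for all test functions $f$. This hypothesis is preserved when the metric is scaled up, which decreases $\sigma$. Constants depend only on $(X,g)$ and $L$ unless we indicate otherwise.

Test functions are Lipschitz and compactly supported, and need not vanish on $\p M$. By completeness they are dense in $H^1(M)$. We write $\eta$ for the outward conormal. Weak equations and inequalities are understood against test functions, so they include the Neumann condition or the corresponding inequality. Put
\[
a=(\sigma^2+|A|^2)^{1/2},\qquad \kappa=\frac n{n-1}.
\]
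We write $B_s(x)$ for intrinsic balls, $\cB_s(p)$ for ambient balls, and $M_s(p)=F^{-1}(\cB_s(p))$. A \emph{piece} of $M_s(p)$ is a union of some of its components.

\subsection{Sobolev inequality and monotonicity}
The divergence theorem for an extension of the normal of $\p X$ gives
\begin{equation}\label{trace}
\int_{\p M}|f|\le C\int(|\nabla f|+\sigma|f|).
\end{equation}
Embed $X$ isometrically in a Euclidean space. The Michael--Simon inequality \cite{MS} and \eqref{trace} give $\|f\|_\kappa\le C\int(|\nabla f|+|f|)$, hence
\begin{equation}\label{sob}
\|f\|_{2\kappa}^2\le C\int(|\nabla f|^2+f^2).
\end{equation}
We use three standard facts.
\begin{enumerate}
\item[(a)] $|B_s(x)|\ge cs^n$ for $s\le1$. Therefore a piece of $M_s(p)$ of finite area is properly immersed in $\cB_s(p)$, and a noncompact $M$ has infinite area.
\item[(b)] If $S$ is a piece of $M_2(p)$, $v\in H^1(S)$, and $\Delta v\ge-1$ weakly, then
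\[
\sup_{S\cap M_1(p)}v\le\ell+\omega\bigl(\|(v-\ell)_+\|_{L^2(S)}\bigr)\qquad(\ell\ge0),
\]
where $\omega(t)\to0$ as $t\to0$. This is De Giorgi's lemma, which uses only \eqref{sob} and ambient cutoffs.
\item[(c)] If $\sigma$ is small and $S$ is a piece of $M_1(p)$, then $|S\cap M_s(q)|\le C|S|s^n$ for $q\in\cB_{1/2}(p)$ and $s\le1/2$. This is the monotonicity formula; see \cite{GLZ} for the boundary case.
\end{enumerate}

\begin{lemma}\label{bump}
Let $0<\vartheta<1/8$, and let $\sigma$ be small depending on $\vartheta$. For each $p\in X$ there is a smooth $\phi\ge0$ supported in $\cB_{1/2}(p)$, with $\|\phi\|_{C^1}\le C_\vartheta$ and $\phi\le Cd_X(p,\cdot)^{1-n}$, whose restriction to $M$ satisfies
\[
\p_\eta\phi=0,\qquad \Delta\phi\le C-c\,\vartheta^{-n}1_{M_\vartheta(p)} .
\]
The constants $C,c$ do not depend on $\vartheta$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a nonincreasing cutoff, equal to $1$ on $[0,1/4]$ and to $0$ beyond $1/3$. Put $\gamma(s)=(\vartheta^2+s^2)^{-n/2}\zeta(s)$ and $\phi_0(s)=\int_s^\infty t\gamma(t)\,dt$. Since $\gamma'\le0$, the trace of the Euclidean Hessian of $\phi_0(|x|)$ over any $n$-plane is at most
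\[
-n\gamma-s\gamma'\le C-c\,\vartheta^{-n}1_{\{s\le2\vartheta\}},\qquad s=|x| .
\]
Away from $\p X$, take $\phi=\phi_0(|x-p|)$ in normal coordinates. Near $\p X$, take $\phi=\phi_0(|x-p|)+\phi_0(|x-p^*|)$ in Fermi coordinates, where $p^*$ is the reflection of $p$. Replacing the Euclidean metric by that of $X_\sigma$ changes the trace by at most $C_\vartheta\sigma$.
\end{proof}

\subsection{Bochner and Simons inequalities}
The next two estimates are versions of those of Schoen and Yau \cite{SY76} and of Schoen, Simon and Yau \cite{SSY}.

\begin{lemma}
Let $\zeta$ be bounded and Lipschitz. If $v\in H^2_{\rm loc}$ near $\supp\zeta$, $\p_\eta v=0$, and $\nabla v\in L^2(\supp\zeta)$, then
\begin{equation}\label{boch}
\int\zeta^2\bigl(|\nabla^2v|^2+a^2|\nabla v|^2\bigr)\le C\int\zeta^2(\Delta v)^2+C\int(\zeta^2+|\nabla\zeta|^2)|\nabla v|^2 .
\end{equation}
For every $f\in H^1(M)$,
\begin{equation}\label{sim}
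\int\bigl(|\nabla A|^2+a^4\bigr)f^2\le C\int a^2\bigl(|\nabla f|^2+f^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By completeness, and because $af\in L^2$ by \eqref{stab}, we may assume that $\zeta$ and $f$ have compact support. The form $\alpha=\zeta\,dv$ has no normal component on $\p M$, the boundary $\p M$ is convex, and $\Ric_M\ge-\frac{n-1}n|A|^2-C$. Bochner's formula gives
\[
\int|\nabla\alpha|^2\le\int|d\alpha|^2+|d^*\alpha|^2+\Bigl(\frac{n-1}n|A|^2+C\Bigr)|\alpha|^2 .
\]
Combining this with \eqref{stab} for $|\alpha|$ proves \eqref{boch}.

The pointwise inequalities of \cite{SSY} give
\begin{equation}\label{simpt}
\tfrac12\Delta|A|^2\ge|\nabla A|^2-|A|^4-C\sigma^2a^2,\qquad
|\nabla A|^2\ge\Bigl(1+\frac1n\Bigr)|\nabla a|^2-C\sigma^4 .
\end{equation}
Insert $af$ in \eqref{stab} and integrate the cross term by parts. We obtain
\[
\int|\nabla A|^2f^2\le C\int a^2(|\nabla f|^2+f^2)+C\Bigl|\int_{\p M}f^2\p_\eta|A|^2\Bigr| .
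\]
Using \eqref{stab} for $af$ once more, we may add $\int a^4f^2$ to the left side. By Lemma \ref{bdry} and $\sigma\le a$, the boundary integral is at most
\[
\eps\int(|\nabla A|^2+a^4)f^2+C_\eps\int a^2(|\nabla f|^2+f^2),
\]
and \eqref{sim} follows.
\end{proof}

\section{Propagation of Flatness}

In this section we prove a Riemannian version of Theorem \ref{flat}. When the center $p$ is fixed we write $M_s$ for $M_s(p)$.

\subsection{Approximate pieces are close to pieces}

\begin{lemma}\label{piece}
There is $\eps>0$ with the following property. If $\chi\in H^1(M_4)$, $0\le\chi\le1$, and
\[
Y=\int_{M_4}|\nabla\chi|^2+|\{0<\chi<1\}|\le\eps,
\]
then some piece $S$ of $M_2$ satisfies $\int_{M_2}(\chi-1_S)^2\le CY$.
\end{lemma}

\begin{proof}
Put $s_i=2+2^{1-i}$ and $\chi_0=\chi$. Suppose $\chi_i$ has been defined on $M_{s_i}$, and let $Y_i\le1$ be the corresponding quantity there. Let $v\in H^1(M_{s_i})$ minimize $\int|\nabla v|^2+(v-\chi_i)^2$. Then $\Delta v=v-\chi_i$ weakly, and comparison with $\chi_i$ gives
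\[
\int_{M_{s_i}}|\nabla v|^2+(v-\chi_i)^2\le Y_i .
\]
In particular $T=\{1/4<v<3/4\}$ has area at most $17Y_i$. On $M_{s_{i+1}}$ define
\[
\chi_{i+1}=\min\{1,(3v-1)_+\}.
\]

Let $\zeta$ be an ambient cutoff supported in $\cB_{s_i}$, equal to $1$ on $\cB_{s_{i+1}}$, with $|\nabla\zeta|\le C2^i$. By \eqref{boch} and \eqref{sob}, $\|\zeta\nabla v\|_{2\kappa}^2\le C4^iY_i$. Hence
\[
\int_{M_{s_{i+1}}}|\nabla\chi_{i+1}|^2\le9\|\zeta\nabla v\|_{2\kappa}^2|T|^{1/n}\le C4^iY_i^{1+1/n}.
\]
Next let $\beta$ be a cutoff supported in $(1/4,3/4)$ and equal to $1$ on $[1/3,2/3]$. Applying \eqref{sob} to $\zeta\beta(v)$ gives $|\{0<\chi_{i+1}<1\}|\le(C4^iY_i)^\kappa$. Thus
\[
Y_{i+1}\le C^{i+1}Y_i^{1+1/n},
\]
and $Y_i\le4^{-i}Y$ for all $i$ if $\eps$ is small.

Where $\chi_i\in\{0,1\}$ we have $|\chi_{i+1}-\chi_i|\le3|v-\chi_i|$. So $\|\chi_{i+1}-\chi_i\|_2^2\le10Y_i$. It follows that $\chi_i$ converges in $H^1(M_2)$ to a function with zero gradient and values in $\{0,1\}$, at $L^2$ distance at most $CY^{1/2}$ from $\chi$.
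\end{proof}

\subsection{A regularity criterion}
The following lemma is a free boundary variant of the $\eps$-regularity theorem of Bellettini \cite{Bel}. We give a direct proof.

\begin{lemma}\label{epsreg}
For each $\Lambda$ there is $\eps>0$ such that the following holds when $\sigma\le\eps$. If $S$ is a piece of $M_1(p)$ with $|S|\le\Lambda$ and $\int_S|A|\le\eps$, then $|A|\le8$ on $S\cap M_{1/4}(p)$.
\end{lemma}

\begin{proof}
For $q\in\cB_{1/2}(p)$ and $s\le1/2$, put $e(q,s)=s^{1-n}\int_{S\cap M_s(q)}|A|$. We claim that there is $\vartheta$ such that, for every small $\eps'$,
\begin{equation}\label{decay}
e(q,s)\le\eps'\quad\Longrightarrow\quad e(q,\vartheta s)\le\eps',
\end{equation}
provided $\sigma$ is small depending on $\eps'$ and $\Lambda$.

Rescale so that $s=1$, and write $S_t=S\cap M_t(q)$. By (c), $|S_1|\le C\Lambda$. Let $\zeta$ be an ambient cutoff supported in $\cB_1(q)$ and equal to $1$ on $\cB_{3/4}(q)$. By (a) it has compact support in $S_1$. Now \eqref{sob}, \eqref{sim} and H\"older's inequality give, on $S_1$,
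\[
\|a\zeta^{n+1}\|_{2\kappa}\le C\|a\zeta^n\|_2\le C\|a\zeta^{n+1}\|_{2\kappa}^{n/(n+1)}\|a\|_1^{1/(n+1)} .
\]
So $\|a\zeta^n\|_2\le C\|a\|_1$, and \eqref{sim} yields
\[
\int_{S_{1/2}}\bigl(a^2+a^4+|\nabla A|^2\bigr)\le C(\eps'+\Lambda\sigma)^2 .
\]

For $\sigma\le\mu\le1$, the function $b=(\mu^2+|A|^2)^{1/2}$ satisfies $\Delta b\ge-Ca^3$ pointwise, by \eqref{simpt}. Multiply by the function $\phi$ of Lemma \ref{bump} and integrate by parts. Lemma \ref{bdry}, applied to $\phi/b$, bounds the boundary term by $C_{\vartheta,\mu,\Lambda}\sigma$. Therefore
\[
\vartheta^{-n}\int_{S_\vartheta}b\le C\int_{S_{1/2}}b+C_\vartheta\int_{S_{1/2}}a^3+C_{\vartheta,\mu,\Lambda}\sigma ,
\]
and so
\[
e(q,\vartheta)\le C\vartheta(\eps'+\Lambda\mu)+C_\vartheta(\eps'+\Lambda\sigma)^2+C_{\vartheta,\mu,\Lambda}\sigma .
\]
Choosing $\vartheta$, $\eps'$, $\mu$ and $\sigma$ small in this order proves \eqref{decay}.

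If $\eps$ is small, iteration gives $e(q,s)\le C\eps'$ for all these $q$ and $s$. Let $x$ maximize $(1/2-d_X(p,F(x)))|A|(x)$ on the compact set $S\cap\overline{M_{1/2}(p)}$, and suppose the maximum exceeds $2$. Put $s=1/|A|(x)$. Then $|A|\le2/s$ on $B_s(x)$, and elliptic estimates give $e(F(x),s)\ge c$. This is impossible for small $\eps'$.
\end{proof}

\begin{lemma}\label{crit}
For each $\Lambda$ there is $\eps>0$ such that the following holds when $\sigma\le\eps$. Let $p=F(x)$, and let $v\in H^1(M_4)$ be continuous, with $0\le v\le\Lambda$ and $\Delta v\ge-1$ weakly. If
\[
v(x)\ge1,\qquad \int_{M_4}v\le\Lambda,\qquad\int_{M_4\cap\{v>1/2\}}\bigl(|\nabla v|^2+|A|\bigr)\le\eps,
\]
then $|A|\le8$ on $B_{1/4}(x)$.
\end{lemma}

\begin{proof}
Divide $(1/2,3/4)$ into $m$ equal intervals. One of them, $J$, satisfies $|\{v\in J\}|\le2\Lambda/m$. Let $\chi$ be the function of $v$ that increases linearly from $0$ to $1$ across $J$. In Lemma \ref{piece} we have $Y\le16m^2\eps+2\Lambda/m$, which is as small as we wish if we choose first $m$ and then $\eps$. We obtain a piece $S$ of $M_2$ with
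\[
|S\setminus\{v>1/2\}|+|(M_2\cap\{v>3/4\})\setminus S|\le CY,\qquad |S|\le2\Lambda+1 .
\]
By (b), applied to $M_2\setminus S$ with $\ell=3/4$, we have $v<1$ on $M_1\setminus S$. Hence $x\in S$.

Taking for $f$ in \eqref{sim} the square of an ambient cutoff, restricted to $S$, gives $\int_{S\cap M_1}a^4\le C|S|$. So $\int_{S\cap M_1}|A|\le\eps+C_\Lambda Y^{3/4}$, and Lemma \ref{epsreg} applies.
\end{proof}

\subsection{Flat balls extend}

\begin{proposition}\label{prop}
Let $M_j\to X_{\sigma_j}$ satisfy \eqref{stab} with a fixed $L$, where $\sigma_j\to0$, and let $x_j\in M_j$. If $\sup_{B_1(x_j)}|A|\to0$, then $\sup_{B_R(x_j)}|A|\to0$ for every $R$.
\end{proposition}

Theorem \ref{flat} follows by contradiction, after projecting $\R^{n+1}$ onto larger and larger flat tori.

\begin{proof}
We omit the index $j$ where possible. Let $0\le\varphi\le1$ be a smooth bump function supported in $B_{1/4}(x_j)$, with $|\nabla\varphi|\le C$ and $\int\varphi\ge c$. Let $f\in H^1(M)$ be the weak solution of
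\[
f-\Delta f=\varphi .
\]
Then $0<f\le1$, $\int f\le\int\varphi\le C$, and $f\ge c$ on $B_{1/4}(x_j)$. In particular $|\{f>t\}|\le C/t$. Put $w=|\nabla f|$. We have
\begin{equation}\label{fbounds}
\int\Bigl(w^2+|\nabla^2f|^2+a^4f^2+\frac{w^4}{f^2}\Bigr)\le C .
\end{equation}
The first three terms are bounded by the equation, \eqref{boch} and \eqref{sim}. For the last one we use an argument of Lions and Villani \cite{LV}. Integrating the divergence of $\zeta^4w^2\nabla f/f$ gives
\[
\int\zeta^4\frac{w^4}{f^2}\le C\int\zeta^4|\nabla^2f|^2+C\int|\nabla\zeta|^4f^2,
\]
and we let $\zeta$ run through intrinsic cutoffs tending to $1$.

For each fixed $s<1/8$, all large $j$ and all $p$, we also have
\begin{equation}\label{mass}
\int_{M_s(p)}f\le Cs^n .
\end{equation}
Indeed, for $t>0$ the function $(f-t)_+$ vanishes off a set of finite area, and $\Delta(f-t)_+\ge-\varphi$ weakly. Test this with the function $\phi$ of Lemma \ref{bump} for $\vartheta=s$. Since $B_{1/4}(x_j)$ is an almost flat graph, $\int\phi\varphi\le C$ independently of $s$. Letting $t\to0$ gives \eqref{mass}.

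\medskip
\emph{Step 1. For every $t>0$ and $q<4$,}
\begin{equation}\label{step1}
\int_{\{f>t\}}a^q\longrightarrow0 .
\end{equation}
Fix $t$, and then a small $\delta$. Call $p\in X$ \emph{bad} if
\[
\int_{M_{4\delta}(p)}\Bigl(a^4f^2+\frac{w^4}{f^2}\Bigr)\ge\gamma\delta^{n-4},
\]
where $\gamma$ is small depending only on $t$. Suppose that $f(x)\ge t$ and $F(x)$ is not bad. Rescale by $1/\delta$. By \eqref{mass} and H\"older's inequality, Lemma \ref{crit} applies to $v=f/t$ with $\Lambda=C/t$. Hence $|A|\le8/\delta$ on $B_{\delta/4}(x)$.

By \eqref{fbounds}, the $\delta$-neighborhood of the bad set is covered by $C_t\delta^{4-n}$ balls of radius $\delta$. Let $\xi=\min\{1,d_X(\cdot,\text{bad set})/\delta\}$. By \eqref{mass},
\begin{equation}\label{xi}
\int f^2|\nabla\xi|^2\le C_t\delta^2,\qquad\int_{\{\xi<1\}}f\le C_t\delta^4 .
\end{equation}

Let $U$ be the union of those components of $\{f>t,\ \xi>0\}$ that meet $\supp\varphi$. Fix a radius $\rho\ll\delta$ independent of $j$. For $x\in U$ the ball $B_\rho(x)$ is a graph with bounded curvature, and the mean value inequality gives $\int_{B_\rho(x)}f\ge c(t,\rho)$. Since $\int f\le C$, each point of $U$ is joined to $\supp\varphi$ by a chain of such balls whose length is bounded independently of $j$. The limits of these balls are Euclidean minimal hypersurfaces, hence real analytic, and the first one is flat. Therefore $\sup_U|A|\to0$.

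On the remaining components $\varphi=0$. Testing the equation with $\xi^2(f-t)_+1_{M\setminus U}$ gives
\[
\int_{M\setminus U}\xi^2(f-t)_+^2\le\int f^2|\nabla\xi|^2 .
\]
With \eqref{xi}, this shows that $|\{f>2t\}\setminus U|\le C_t\delta^2$. As $\delta$ is arbitrary, $a\to0$ in measure on $\{f>2t\}$. The $L^4$ bound in \eqref{fbounds} now gives \eqref{step1}.

\medskip
\emph{Step 2. There is $K$ such that, for every $t>0$,}
\begin{equation}\label{step2}
\int_{\{f>t\}}(w-Kf)_+^2\longrightarrow0 .
\end{equation}
Let $\tilde f\in H^1(M)$ solve $\tilde f-\Delta\tilde f=|\nabla\varphi|$ weakly. For a suitable $K$ we have $\tilde f\le Kf$ on $B_{1/4}(x_j)$, and hence everywhere by the maximum principle. Bochner's formula and the convexity of $\p M$ give $w-\Delta w\le|\nabla\varphi|+Ca^2w$ weakly. So $u=(w-\tilde f)_+$ is bounded in $H^1$ and satisfies
\[
u-\Delta u\le Ca^2w\quad\text{weakly}.
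\]
Let $\beta$ be the function of $f$ that is $0$ for $f\le te^{-T}$, is $1$ for $f\ge t$, and is linear in $\log f$ in between. Then $\|w\nabla\beta\|_2\le C/T$ by \eqref{fbounds}. Testing with $\beta^2\min\{u,1\}$ and using $u\le w$, we find
\[
\int_{\{f>t\}}u\min\{u,1\}\le C\int_{\{f>te^{-T}\}}a^2w+\frac CT .
\]
The integral on the right tends to $0$ by \eqref{step1}, since $\|w\|_4\le C$. As $T$ is arbitrary, $u\to0$ in measure on $\{f>t\}$, and the $L^4$ bound on $w$ gives \eqref{step2}.

\medskip
\emph{Step 3.} By analyticity it suffices to show that $\sup_{B_R(x_j)}|A|$ is bounded for each $R$. Suppose not. After passing to a subsequence, there is $R_0\in[1,\infty)$ such that this supremum is bounded for $R<R_0$ and tends to infinity for $R>R_0$.

For $R<R_0$, the balls $B_R(x_j)$ and the functions $f$ converge smoothly along a subsequence. By \eqref{step2} the limit function satisfies $|\nabla f|\le Kf$. Hence there is $t>0$ such that, for each $R<R_0$, we have $f\ge t$ on $B_R(x_j)$ when $j$ is large.

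For small $\delta$, choose $y_j$ with $|A|(y_j)\to\infty$ and $z_j\in B_{R_0-\delta/20}(x_j)$ with $d(y_j,z_j)\le\delta/8$. By \eqref{mass}, \eqref{step1} and \eqref{step2},
\[
\int_{M_{4\delta}(F(z_j))\cap\{f>t/2\}}\bigl(\delta^{2-n}w^2+\delta^{1-n}|A|\bigr)\le C\delta^2+o(1).
\]
If $\delta$ is small depending on $t$, Lemma \ref{crit} applies at $z_j$ to $v=f/t$, after rescaling by $1/\delta$. It gives $|A|(y_j)\le8/\delta$, a contradiction.
\end{proof}

\section{The Curvature Scale and Subsolutions of Large Mass}

From now on $\sigma=1$, so $a\ge1$.

\subsection{The curvature scale}
Define
\[
r(x)=\inf_{y\in M}\Bigl(d(x,y)+\frac1{a(y)}\Bigr).
\]
Then $r$ is $1$-Lipschitz and $0<r\le1/a\le1$. Fix a small $\theta>0$ with the following property. For each $x$, the ball $B_{8\theta r(x)}(x)$ is a graph, it satisfies uniform $C^k$ estimates after rescaling by $1/r(x)$, and intrinsic distances in it are at most twice the ambient ones.

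\begin{lemma}\label{nondeg}
For each $\theta'>0$ there is $c>0$ such that $\sup_{B_{\theta'r(x)}(x)}a\ge c/r(x)$ for all $x\in M$.
\end{lemma}

\begin{proof}
Otherwise $r(x_j)\sup_{B_{\theta'r(x_j)}(x_j)}a\to0$ along a sequence, and in particular $r(x_j)\to0$. After rescaling, Proposition \ref{prop} gives $r(x_j)\sup_{B_{2r(x_j)}(x_j)}a\to0$. But by the definition of $r$, that ball contains a point where $1/a<2r(x_j)$.
\end{proof}

Cover $M$ by balls $B_i=B_{\theta r(x_i)}(x_i)$ whose doubles have bounded overlap. Choose a partition of unity $\zeta_i$ subordinate to the doubles, with $|\nabla^k\zeta_i|\le Cr^{-k}$ for $k\le2$ and $\p_\eta\zeta_i=0$. The last condition is arranged by reflection, as in Lemma \ref{bump}. If $u$ is $1$-Lipschitz, then $\tilde u=\sum u(x_i)\zeta_i$ satisfies
\begin{equation}\label{smooth}
|\tilde u-u|\le r/2,\qquad|\nabla\tilde u|\le C,\qquad|\Delta\tilde u|\le C/r,\qquad\p_\eta\tilde u=0 .
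\end{equation}

Let $\lambda_0(M)$ be the bottom of the Neumann spectrum of $-\Delta$. In the rest of this section we assume $\lambda_0(M)>0$, and constants may depend on it.

\begin{lemma}
For all $v\in H^1(M)$, and for all $v$ in the domain of the Neumann Laplacian, respectively,
\begin{equation}\label{hardy}
\int\frac{v^2}{r^2}\le C\int|\nabla v|^2,\qquad\int\frac{v^2}{r^4}\le C\int(\Delta v)^2 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{nondeg} and the derivative estimates, $a\ge c/r$ on a definite fraction of each $B_i$. Summing the Poincar\'e inequalities on these balls gives
\[
\int\frac{v^2}{r^2}\le C\int\bigl(|\nabla v|^2+a^2v^2\bigr),\qquad
\int\frac{v^2}{r^4}\le C\int\Bigl(\frac{|\nabla v|^2}{r^2}+a^4v^2\Bigr).
\]
The first inequality, \eqref{stab} and $\lambda_0>0$ prove the first claim. Now apply the first inequality to $|\nabla v|$ and insert the result in the second. By \eqref{sim} and \eqref{boch}, we get $\int v^2r^{-4}\le C\int((\Delta v)^2+|\nabla v|^2+v^2)$. This is at most $C\int(\Delta v)^2$, since $\lambda_0>0$.
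\end{proof}

\subsection{Subsolutions}
Fix a nonzero smooth function $0\le\chi\le1$ with compact support.

\begin{proposition}\label{subsol}
For every $\mu>0$ and $N>0$ there is a compactly supported $\psi\in H^1(M)$, continuous on the open set where it is positive, such that
\[
0\le\psi\le r,\qquad\int r\psi\ge N,\qquad \Delta\psi\ge-\frac\mu{r^2}\psi\quad\text{weakly off }\supp\chi .
\]
\end{proposition}

\begin{proof}
We may assume that $\mu$ is small. By \eqref{hardy}, $r^{-2}(-\Delta)^{-1}$ is a bounded positivity preserving operator on $L^2$. A Neumann series therefore gives $G\ge0$ in $H^1(M)$ with
\[
-\Delta G=\frac\mu{r^2}G+\chi,\qquad\int\frac{G^2}{r^4}<\infty .
\]
Put $W=\gamma G/r^3$, where $\gamma>0$ is so small that
\begin{equation}\label{half}
\int WG\le\frac12\int\chi .
\end{equation}
Let $D$ run through an increasing exhaustion of $M$ by precompact relatively open domains containing $\supp\chi$. Solve
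\[
\Bigl(-\Delta+W-\frac\mu{r^2}\Bigr)\psi_D=\chi,\qquad(-\Delta+W)u_D=\chi
\]
in $D$, with the Neumann condition on $\p M$ and the Dirichlet condition on the rest of the boundary. Extend both functions by zero. The two operators are coercive by \eqref{hardy}, and $0\le u_D\le\psi_D\le G$.

We first prove a bound of Keller--Osserman type \cite{Oss}. Since $G\ge\psi_D$,
\[
\Delta\psi_D\ge\frac{\gamma\psi_D^2}{r^3}-\frac{\mu\psi_D}{r^2}-\chi .
\]
Let $\tilde r$ be as in \eqref{smooth} and let $K\ge1$. On $\{\psi_D>K\tilde r\}$ we get
\[
\Delta(\psi_D-K\tilde r)\ge(\gamma K/2-C)\,\psi_D/r^2 .
\]
For large $K$, independent of $D$, the maximum principle gives $\psi_D\le K\tilde r\le2Kr$. So $\psi_D/2K$ has all the required properties except possibly the bound on the integral. It remains to show that $\int r\psi_D$ is unbounded.

Suppose it is bounded. The operator $\mathcal H=r^2(-\Delta+W)$ is self-adjoint on $L^2(D,r^{-2}d\mathrm{vol})$ and generates a sub-Markovian semigroup. Put $v_s=e^{-s\mathcal H}(r^2\chi)\ge0$. Then
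\[
u_D=\int_0^\infty v_s\,ds,\qquad\psi_D=\int_0^\infty e^{\mu s}v_s\,ds,\qquad\int\frac{v_s}{r^2}\le\int\chi .
\]
The elementary inequality $r^{-1}\le re^{\mu s}+r^{-2}e^{-\mu s/2}$ yields
\[
\int\frac{u_D}r\le\int r\psi_D+\frac2\mu\int\chi .
\]
Hence $u_D$ increases to a weak solution $u\le G$ of $(-\Delta+W)u=\chi$ on $M$, with $\int u/r<\infty$.

Let $\tilde d$ be the smoothing \eqref{smooth} of the distance from a point. It is proper because $M$ is complete. Let $\zeta$ be a cutoff on $\R$ equal to $1$ on $[-1,1]$, and put $\zeta_R=\zeta(\tilde d/R)$. Then $\zeta_R$ has compact support, $\p_\eta\zeta_R=0$, and $|\Delta\zeta_R|\le C/(Rr)$. Testing with $\zeta_R$ and letting $R\to\infty$, we obtain
\[
\int\chi=\int Wu\le\int WG .
\]
This contradicts \eqref{half}.
\end{proof}

\section{The Gap Function and Proof of Main Theorem}

Let $X$ and $M$ be as in Theorem \ref{main}. We write $d_X(x,y)$ for the ambient distance between $F(x)$ and $F(y)$.

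\subsection{Consequences of the curvature assumptions}

\begin{lemma}\label{Phi}
In case (ii) there are $c>0$ and a Lipschitz function $\Phi$ on $X$, smooth near $\p X$, such that $\Delta\Phi\ge c$ in the barrier sense in the interior of every minimal hypersurface.
\end{lemma}

\begin{proof}
Let $\rho$ be the distance to $\p X$. By Calabi's argument and the Riccati equation, $\rho$ has at each point a smooth upper support function $\bar\rho$ with
\[
|D\bar\rho|=1,\qquad\Delta_X\bar\rho\le-c_0<0,\qquad D^2\bar\rho\le Cg .
\]
Let $P$ be a hyperplane whose unit normal is $\cos\alpha\,D\bar\rho+\sin\alpha\,e$, where $e$ is a unit vector orthogonal to $D\bar\rho$. Then
\[
\tr_PD^2\bar\rho=\cos^2\alpha\,\Delta_X\bar\rho+\sin^2\alpha\bigl(\Delta_X\bar\rho-D^2\bar\rho(e,e)\bigr)\le-c_0\cos^2\alpha+C\sin^2\alpha .
\]
Hence $\tr_PD^2e^{-\lambda\bar\rho}\ge\lambda e^{-\lambda\bar\rho}\bigl(c_0\cos^2\alpha+(\lambda-C)\sin^2\alpha\bigr)$. Take $\Phi=e^{-\lambda\rho}$ with $\lambda$ large.
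\end{proof}

If $M$ is compact, then $Q(1)<0$. This is clear in case (i). In case (ii) it holds because $\p M\ne\emptyset$ by Lemma \ref{Phi}. So it remains to exclude a noncompact $M$, and we assume from now on that $M$ is noncompact.

\begin{lemma}\label{gap}
$M$ satisfies \eqref{stab} for some $L$, and $\lambda_0(M)>0$.
\end{lemma}

\begin{proof}
Since the index is finite, $M$ is stable outside a compact set $K$, by the argument of \cite{FC}. The ambient terms in $Q$ have a favorable sign, and $|A|$ is bounded near $K$. A partition of unity $\zeta_1^2+\zeta_2^2=1$ therefore gives \eqref{stab}.

We claim that $\int f^2\le C\int|\nabla f|^2$ for $f$ supported off $K$. In case (i) this follows at once from stability. In case (ii), Lemma \ref{Phi} gives
\[
c\int f^2\le C\int_{\p M}f^2+C\int|f||\nabla f|,
\]
and stability bounds the boundary integral by $C\int|\nabla f|^2$. So the essential spectrum of $-\Delta$ is bounded away from $0$. Finally, $0$ is not an eigenvalue, because $M$ has infinite area.
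\end{proof}

\subsection{The gap function}
We recall a standard fact about disjoint sheets; see \cite{ACS} for the free boundary case. Suppose that two sequences of disjoint minimal graphs converge smoothly, and that their limits share a point away from the edges of the graphs. Near that point the limits coincide, and the distance between the graphs, divided by its value at the point, subconverges to a positive solution of
\begin{equation}\label{jac}
\Delta u+\bigl(|A|^2+\Ric(\nu,\nu)\bigr)u=0,\qquad\p_\eta u=h_{\p X}(\nu,\nu)u .
\end{equation}
Indeed, disjointness forces the limits to be tangent. The difference of the two graphs is then a positive solution of a linear elliptic problem, and the Harnack and Schauder estimates apply.

The following one-sided estimate is a consequence of Lemma \ref{nondeg}.

\begin{lemma}\label{oneside}
There is $K\ge2$ such that $d_X(x,y)\le K^{-1}\min\{r(x),r(y)\}$ implies $r(x)\le Kr(y)$.
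\end{lemma}

\begin{proof}
Otherwise there are $x_j,y_j$ with $r(y_j)/r(x_j)\to0$ and $d_X(x_j,y_j)/r(y_j)\to0$. In particular $r(y_j)\to0$. The graphical balls about $x_j$ and $y_j$ are disjoint in $M$, because $r$ is $1$-Lipschitz. So their images are disjoint. Rescale by $1/r(y_j)$. The first ball has a flat limit, and the two limits have a common point. Hence the second limit is flat near that point, contradicting Lemma \ref{nondeg}.
\end{proof}

Call $y$ a \emph{neighbor} of $x$ if $d(x,y)\ge\theta r(x)$ and $r(y)\ge r(x)/K$. Define
\[
\tau(x)=\min\Bigl\{\theta r(x),\ \inf_{y\text{ neighbor of }x}d_X(x,y)\Bigr\}.
\]
Since $F$ is a homeomorphism onto its image, $\tau$ has a positive lower bound on each compact subset of $M$.

\begin{lemma}\label{pack}
$\int_Mr\tau<\infty$.
\end{lemma}

\begin{proof}
It suffices to bound the integral of $\tau$ over $E=\{\rho<r\le2\rho\}$ independently of $\rho$, and then to sum over dyadic $\rho\le1$. By Vitali's selection there are disjoint intrinsic balls $B_{\tau_i}(x_i)$, with $x_i\in E$ and $\tau_i=\tau(x_i)$, such that each $x\in E$ satisfies $\tau(x)\le2\tau_i$ and $d(x,x_i)\le3\tau_i$ for some $i$. The balls $B_{3\tau_i}(x_i)$ are graphs, so
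\[
\int_E\tau\le C\sum_i\tau_i^{n+1}.
\]
Let $i\ne k$ and $\tau_i\ge\tau_k$. If $d(x_i,x_k)<\theta r(x_i)$, then $d_X(x_i,x_k)\ge d(x_i,x_k)/2\ge\tau_i/2$. Otherwise $x_k$ is a neighbor of $x_i$, and $d_X(x_i,x_k)\ge\tau_i$. So the ambient balls $\cB_{\tau_i/4}(F(x_i))$ are disjoint, and $\sum\tau_i^{n+1}\le C\operatorname{Vol}(X)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{gap}, the results of Section 4 apply. Let $\psi_j$ be given by Proposition \ref{subsol} with $\mu=1/j$ and $N=j$. The numbers $m_j=\sup_M\psi_j/\tau$ are finite, and $m_j\to\infty$ by Lemma \ref{pack}. Call a sequence of points $x_j$, indexed by some subsequence, \emph{extremal} if
\[
\psi_j(x_j)\ge(1-o(1))\,m_j\tau(x_j).
\]
Since $\psi_j\le r$, an extremal sequence has $\tau(x_j)/r(x_j)\to0$. In particular it leaves every compact set, including $\supp\chi$.

Take an extremal sequence, and choose neighbors $y_j$ with $d_X(x_j,y_j)\le(1+o(1))\tau(x_j)$. Rescale by $1/r(x_j)$ and pass to a subsequence. The graphical balls about $x_j$ converge smoothly to a minimal hypersurface $\Sigma$ with base point $x_\infty$. The ambient space of $\Sigma$ is a rescaling of $X$ if $r(x_j)\not\to0$, and is Euclidean space or a half-space otherwise.

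The point $y_j$ does not lie in $B_{8\theta r(x_j)}(x_j)$, since in that ball intrinsic and ambient distances are comparable. So it lies on a second graph of definite size, disjoint from the first. On a small ball $B\subset\Sigma$ about $x_\infty$, the distance to this second graph, divided by $\tau(x_j)$, converges to a positive solution $u$ of \eqref{jac} with $u(x_\infty)=1$.

Identify $B$ with the corresponding subsets of $M$. For $x\in B$, the nearest point of the second graph is a neighbor of $x$, by Lemma \ref{oneside}. Hence
\begin{equation}\label{tauu}
\frac{\tau}{\tau(x_j)}\le u+o(1)\quad\text{uniformly on }B .
\end{equation}
By extremality, $\hat\psi_j=\psi_j/\psi_j(x_j)$ satisfies
\[
\hat\psi_j\le u+o(1),\qquad\hat\psi_j(x_j)=1 .
\]

The curvature assumptions give $\Delta u\le0$ and $\p_\eta u\ge0$. In the rescaled metric we also have $\Delta\hat\psi_j\ge-C/j$ weakly. Thus $u+o(1)-\hat\psi_j$ is a nonnegative weak supersolution up to errors that tend to zero, and its value at $x_j$ tends to zero. Apply the weak Harnack inequality \cite[Theorem 8.18]{GT}, after even reflection across the free boundary if there is one. After shrinking $B$, it gives
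\begin{equation}\label{L1}
\hat\psi_j\longrightarrow u\quad\text{in }L^1(B).
\end{equation}
So $u$ is also weakly subharmonic. Comparing with \eqref{jac}, we conclude that
\begin{equation}\label{rigid}
A=0\ \text{ and }\ \Ric(\nu,\nu)=0\ \text{ on }B,\qquad h_{\p X}(\nu,\nu)=0\ \text{ on }B\cap\p\Sigma .
\end{equation}

If $r(x_j)\to0$, the first equality contradicts Lemma \ref{nondeg}. So $\Sigma$ lies in $X$, up to a fixed scale. In case (i), the second equality is a contradiction.

In case (ii), \eqref{rigid} shows that $B$ contains no boundary point of $\Sigma$. Let $Z\subset X$ be the set of limits of $F(x_j)$ over all extremal sequences. It is nonempty, and it is compact by a diagonal argument. Choose the extremal sequence above so that its limit maximizes $\Phi$ on $Z$. By \eqref{L1}, each $x'\in B$ is a limit of points $x_j'$ with $\hat\psi_j(x_j')\to u(x')$. By \eqref{tauu}, the sequence $x_j'$ is again extremal. So the image of $B$ lies in $Z$, and $\Phi|_B$ has an interior maximum at $x_\infty$. This contradicts Lemma \ref{Phi} and completes the proof. \qed

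\section{Appendix: the boundary term in Simons' inequality}

We return to the setting of Section 2.

\begin{lemma}\label{bdry}
For every test function $\phi$,
\[
\Bigl|\int_{\p M}\phi\,\p_\eta|A|^2\Bigr|\le C\sigma\int_M\bigl(|\nabla A|+a^2\bigr)\bigl(|\nabla\phi|+a|\phi|\bigr).
\]
\end{lemma}

\begin{proof}
Differentiating $\langle\nu,\eta\rangle=0$ along $\p M$ shows that, with a suitable sign convention, $A(\eta,e)=h_{\p X}(\nu,e)$ for $e$ tangent to $\p M$. Extend the normal of $\p X$ and the tensor $h_{\p X}$ to $X$, with $h_{\p X}(\cdot,\eta)=0$ on $\p X$. Taking tangential parts gives vector fields $N$ and $Y$ on $M$ with
\[
|N|\le C,\qquad|\nabla N|\le Ca,\qquad|Y|\le C\sigma,\qquad|\nabla Y|\le C\sigma a .
\]
On $\p M$ we have $N=\eta$, $Y\perp\eta$ and $\langle Y,e\rangle=A(\eta,e)$.

Let $e,e'$ be unit vectors tangent to $\p M$, and put $b=A(N,N)$. The Codazzi equation gives
\[
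\nabla_\eta A(e,e')=\nabla_eA(\eta,e')+O(\sigma^2)=O(\sigma a),\qquad\nabla_\eta A(\eta,e)=e(b)+O(\sigma^2).
\]
By minimality, $\nabla_\eta A(\eta,\eta)=O(\sigma a)$ as well. Therefore
\[
\p_\eta|A|^2=4Y(b)+O(\sigma a^2).
\]
The error term is estimated by \eqref{trace}. For the main term, let $V=Y(b)N-N(b)Y$. Then $\langle V,\eta\rangle=Y(b)$ on $\p M$, and
\[
\dive V=Y(b)\dive N-N(b)\dive Y+[N,Y](b).
\]
So $|V|\le C\sigma|\nabla b|$ and $|\dive V|\le C\sigma a|\nabla b|$, while $|\nabla b|\le C(|\nabla A|+a^2)$. The divergence theorem for $\phi V$ finishes the proof.
\end{proof}

\end{document}
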